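# Genus two curves with complex multiplication have many primes of bad reduction

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A CM abelian variety has potentially good reduction everywhere, but a curve with CM Jacobian need not. Call a rational prime $p$ *bad* for a curve $C/\overline{\mathbb Q}$ if the stable reduction of $C$ is singular at some place above $p$. We study curves of genus 2 satisfying:

> (∗) $\mathcal O=\operatorname{End}(\operatorname{Jac}C)$ is an order in a quartic CM field $K$, and it contains the integers $\mathcal O_F$ of the real quadratic subfield $F$.

Let $\Delta$ be the discriminant of $\mathcal O$.

**Previous results.** Habegger and Pazuki [HP, Theorem 1.1] proved that only finitely many such curves have no bad prime, provided that $F$ is fixed, $K/\mathbb Q$ is cyclic and $\mathcal O$ is maximal. Frey, Le Fourn and Lorenzo García [FLL] made this explicit under GRH, with the same restrictions. These are the best finiteness results I know. In the other direction, [GL], [Ya] and [LV] bound or compute the bad primes attached to a given field.

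Habegger and Pazuki conjectured finiteness for all orders containing $\mathcal O_F$. They also asked whether it holds without fixing $F$, and whether it holds for good reduction outside a finite set of primes. We prove all three statements for curves satisfying (∗). Moreover, only the size of the finite set needs to be fixed.

**Theorem 1.** There are effective absolute constants $c_0>0$ and $\Delta_0$ such that every curve satisfying (∗) with $\Delta\ge\Delta_0$ has at least $c_0\log\log\Delta$ bad primes. In particular, for each $s\ge 0$, only finitely many curves satisfying (∗) have at most $s$ bad primes.

Let $h$ be the stable Faltings height of $\operatorname{Jac}C$. Let $i_p$ be its normalized intersection number at $p$ with the locus of products of elliptic curves (§2.3), so that $i_p>0$ exactly when $p$ is bad. Theorem 1 follows from:

**Theorem 2.** For $\Delta\ge \Delta_0$, with effective absolute constants:

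- (a) $h\ge\frac1{96}\log\Delta-O(\log\log\Delta)$;
- (b) $\sum_p i_p=5h+O(\log\Delta/\log\log\Delta)$;
- (c) $i_p\ll\log\Delta/\log\log\Delta$ for every prime $p$.

**Scope.** As in [HP, Theorem 1.1], the CM order is the full endomorphism ring, so the Jacobian is simple. I do not treat non-simple Jacobians or orders that do not contain $\mathcal O_F$.

**Method.** The key idea comes from Yang [Ya]. To a CM point reducing to a product he attaches a binary quadratic form, the Gram matrix of two quaternions. He then counts the points with a given form using local densities and the Gross–Keating formula. We attach such a form at every place, including infinity, and replace his exact formulas by upper bounds valid for all orders in (∗). Conjugates very close to the product locus give forms in a thin set, so they are rare.

The comparison with the Faltings height follows [HP], and the use of counting in place of equidistribution follows [BHK]. An $S$-unit analogue for singular moduli is in [HMR]. At the cusp we use a sieve, as Khayutin [Kh] did for other torus orbits.

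## 2. Preliminaries

### 2.1. Notation

Put $A=\operatorname{Jac}C$. Since $A$ is simple, $F$ is the only quadratic subfield of $K$. Let $D$ be its discriminant and $w=\sqrt D\in\mathcal O_F$. Write $|\mathfrak a|$ for the norm of an ideal of $\mathcal O_F$, $\omega(\mathfrak a)$ for its number of prime factors, and $\operatorname{Tr}=\operatorname{Tr}_{F/\mathbb Q}$. We have $\mathcal O=\mathcal O_F+\mathfrak f\mathcal O_K$ for an ideal $\mathfrak f$. Put
$$\Lambda=\{a-\bar a:a\in\mathcal O\},\quad \mathfrak D=\Lambda^2=\mathfrak f^2\mathfrak d_{K/F},\quad \tilde D=|\mathfrak D|,\quad N=\sqrt{D\tilde D}.$$
Then $\Delta=D^2\tilde D$, so $N^2\le\Delta\le N^4$. The integer $\tilde D$ is not a square, since $K$ is not biquadratic.

Fix a CM type $\{\phi_1,\phi_2\}$ and write $\phi_j(y)=iy_j$ for $y\in\Lambda$. This makes $\Lambda$ a lattice of covolume $N$ in $\mathbb R^2$. We have $y_1y_2=\sqrt{\tilde D}\,q(y)$, where $q$ is a primitive integral quadratic form with $|q(y)|=[\Lambda:\mathcal O_Fy]$.

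We assume that $N$ is large. All implied constants are absolute and effective. Put $\mathcal L=\log N/\log\log N$, and write $X\lessapprox Y$ if $|X|\le e^{O(\mathcal L)}Y$. Fixed powers of $\log N$, and of the number of divisors of a positive integer $\le N^{O(1)}$, are $\lessapprox1$.

### 2.2. Galois orbits

Let $\chi$ be the character of $K/F$ and $d_\chi=d_K/D$, so that $N^2=d_\chi|\mathfrak f|^2$. Let $\Xi(s)=\Xi(1-s)$ be the completed $L$-function of $\chi$, with zeros $\varrho$. For real $\sigma\ge1$,
$$\frac{\Xi'}{\Xi}(\sigma)=\sum_\varrho\operatorname{Re}\frac1{\sigma-\varrho}.\tag{2.1}$$

**Lemma 3.** For fixed $\eta>0$, we have $L(1,\chi)\asymp_\eta\exp\sum_{|\mathfrak p|\le N^\eta}\chi(\mathfrak p)/|\mathfrak p|$.

*Proof.* By Stark [St, Lemmas 3 and 8], there is an effective $c_1>0$ such that any zero of $\zeta_K$ within $c_1/\log d_K$ of $1$ is simple and is a zero of the zeta function of a quadratic subfield. That subfield must be $F$. So $L(s,\chi)=\zeta_K(s)/\zeta_F(s)$ has no such zero.

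Put $\sigma_0=1+1/\log N$. For $1\le\sigma\le\sigma_0$ we get $|\sigma-\varrho|\asymp|\sigma_0-\varrho|$. Thus (2.1) is $\ll\Xi'/\Xi(\sigma_0)\ll\log N$. Hence $L'/L\ll\log N$ on $[1,\sigma_0]$, and $L(1,\chi)\asymp L(\sigma_0,\chi)$. Now apply the Euler product and Mertens' estimates. ∎

Let $\mathcal G$ be the set of isomorphism classes of Galois conjugates of $A$ with its polarization and $\mathcal O$-action. Write $\mathbf E$ for the average over $z\in\mathcal G$. Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in each $\mathbb C_p$.

Over $\mathbb C$, a conjugate is given by a lattice $H\subset K$ with a unimodular alternating form $\langle u,u'\rangle=\operatorname{Tr}_{K/\mathbb Q}(\xi\bar uu')$. The form determines the CM type. The lattice is an invertible $\mathcal O$-ideal, because its multiplier ring $\mathcal O$ is quadratic over $\mathcal O_F$. Let $T$ be the norm-one torus of $K/F$. An element $\gamma\in T(\mathbb A_f)$ acts by $(H,\xi)\mapsto(\gamma H,\xi)$.

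**Lemma 4.** The set $\mathcal G$ is a union of $T(\mathbb A_f)$-orbits. Each orbit $\mathcal T$ satisfies
$$\#\mathcal T\gg 2^{-\omega(\mathfrak D)}N\,L(1,\chi)(\log\log N)^{-O(1)}.$$
In particular $N\lessapprox\#\mathcal G$.

*Proof.* The type norm followed by the reflex norm sends an idele $u$ of $K$ to $N_{K/\mathbb Q}(u)\,u/\bar u$. The rational factor acts trivially on isomorphism classes. So the main theorem of complex multiplication [Sh, Theorem 5.15] and Hilbert 90 give the first claim.

We have $\mathcal T\cong T(\mathbb A_f)/T(\mathbb Q)U$, where $U=T(\mathbb A_f)\cap\widehat{\mathcal O}^\times$. Put $U_0=\{u/\bar u:u\in\widehat{\mathcal O}^\times\}$. By Hilbert 90, $T(\mathbb A_f)/T(\mathbb Q)U_0$ is the quotient of $\operatorname{Pic}\mathcal O$ by the image of $\operatorname{Pic}\mathcal O_F$.

The local index of $U_0$ in $U$ is $1$ at $\mathfrak p\nmid\mathfrak D$. At odd $\mathfrak p\mid\mathfrak D$ it is at most $2$: each $\gamma\in U_{\mathfrak p}$ is $\pm1$ in the residue field, and if it is $1$ we can take $u=1+\gamma$. At $\mathfrak p\mid2$ it is bounded, since $U_0\supset U^2$. Finally, $[\mathcal O_K^\times:\mathcal O_F^\times]$ is bounded, so the class number formula gives
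$$\#\operatorname{Pic}\mathcal O/h_F\asymp N L(1,\chi)\prod_{\mathfrak p\mid\mathfrak f}\bigl(1-\chi(\mathfrak p)/|\mathfrak p|\bigr).\qquad∎$$

### 2.3. The height formula

Suppose the curve corresponding to $z\in\mathcal G$ has singular stable reduction at our place above $p$. Then its Jacobian reduces to a polarized product $E_+\times E_-$. Let $\mathbb W$ be the Witt ring of $\overline{\mathbb F}_p$. The polarized deformation ring is $\mathbb W[[t_+,t_-,t]]$, where $t=0$ is the locus of products and $t_\pm$ restrict there to deformation parameters of $E_\pm$.

Put $\theta_p(z)=v_p(t(z))$, where $v_p(p)=1$. If the reduction is smooth, put $\theta_p(z)=0$. Define
$$i_p=\mathbf E\,\theta_p\cdot\log p.$$

Suitably normalized, Igusa's cusp form $\chi_{10}$ has divisor twice the product locus on $\mathcal A_2/\mathbb Z$. This gives the standard formula (compare [HP, §4])
$$10h=2\sum_pi_p-\mathbf E\log\bigl(|\chi_{10}(\tau)|\det Y^5\bigr)+O(1).\tag{2.2}$$
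Here $\tau$ is a Siegel-reduced period matrix of $z$ and $Y=\operatorname{Im}\tau$. Thus $|\operatorname{Re}\tau_{ij}|\le\frac12$, $0\le2Y_{12}\le Y_{11}\le Y_{22}$ and $Y_{11}\ge\sqrt3/2$.

On this domain $|\chi_{10}|\det Y^5$ is bounded, and $|\chi_{10}(\tau)|\gg\min(1,|\tau_{12}|)^2e^{-2\pi\operatorname{tr}Y}$ [HP, §5]. Put $\mu=|\tau_{12}|^2/\det Y$, which is $O(1)$. We obtain
$$\Bigl|5h-\sum_pi_p\Bigr|\ll \mathbf E\log^+(1/\mu)+\mathbf E\,Y_{22}.\tag{2.3}$$

## 3. Proof of Theorem 2(a)

The sublattice $H_0=\mathfrak f\mathcal O_KH\subset H$ gives an isogeny $\varphi:A_0\to A$ of degree $|\mathfrak f|$, where $A_0$ has CM by $\mathcal O_K$.

The four CM types of $K$ are Galois conjugate. So the averaged Colmez formula [AGHM, YZ] gives
$$h(A_0)=-\tfrac12\tfrac{L'}{L}(0,\chi)-\tfrac14\log d_\chi+O(1)=\tfrac12\tfrac{\Xi'}{\Xi}(1)+O(1).$$
Following Colmez [Co], we use (2.1) and the symmetry $\varrho\mapsto1-\bar\varrho$:
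$$\frac{\Xi'}{\Xi}(1)\ge\frac12\sum_\varrho\frac1{1+(\operatorname{Im}\varrho)^2}\ge\frac14\frac{\Xi'}{\Xi}(2)=\frac18\log d_\chi+O(1).$$

Next we bound the change of height (see [Mo] for related computations). Faltings' isogeny formula reads
$$h-h(A_0)=\tfrac12\log|\mathfrak f|-\sum_{p\mid\deg\varphi}\mathbf E\,v_p(\det\operatorname{Lie}\varphi)\log p.$$
Let $\mathfrak o$ be the valuation ring of $\mathbb C_p$. Fargues [Fa] proved that for any $p$-divisible group $G/\mathfrak o$, the cokernel of the Hodge–Tate map $T_pG\otimes\mathfrak o\to\omega_{G^\vee}$ is killed by $p^{2/(p-1)}$. Dually, $\operatorname{Lie}A$ embeds functorially in $T_pA\otimes\mathfrak o$, with colength at most $4/(p-1)$ in its saturation. Here colength means the valuation of the determinant.

At $p$, write $\mathcal O_K=\mathcal O_F[\vartheta]$ and $\mathfrak f=(\varpi)$. Put $R=\mathcal O_F\otimes\mathfrak o\subset\mathfrak o^2$. The Tate modules of $A$ and $A_0$, tensored with $\mathfrak o$, are $R+R\varpi\vartheta$ and $R\varpi+R\varpi\vartheta$.

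The Lie algebra spans a sum of two $K$-eigenlines, one above each embedding of $F$. This plane is $\{a\varpi(\vartheta-s):a\in R[1/p]\}$ for some $s\in\mathfrak o^2$. Its element $a\varpi(\vartheta-s)$ lies in the first lattice only if $a\in R$. It lies in the second if $a\in R$ and $as\in R$. So the quotient of the two saturations is a subquotient of $\mathfrak o^2/R\cong\mathfrak o/\sqrt D$. Therefore
$$v_p(\det\operatorname{Lie}\varphi)\le\tfrac12v_p(D)+4/(p-1).$$
Since $D$ is squarefree up to a factor $4$, summing gives
$$h\ge\tfrac1{16}\log d_\chi+\tfrac12\max(0,\log|\mathfrak f|-\log D)-O(\log\log N).$$
As $D\le d_\chi$, the middle term is at least $\frac1{24}(\log|\mathfrak f|-\log d_\chi)$. Hence $h\ge\frac1{24}\log N-O(\log\log N)$. ∎

## 4. The quadratic forms attached to a conjugate

Fix a place of $\mathbb Q$. We attach to $z\in\mathcal G$ a *marked object*, which carries the polarization, the $\mathcal O$-action and an ordered decomposition.

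- At infinity it is the period lattice $H=H_+\perp H_-$, where $H_+$ is spanned by $u_1=(1,0)$ and $u_2=(\tau_{11},\tau_{12})$.
- At $p$ we consider only $z$ with $\theta_p(z)>0$. The object is the reduction $E_+\times E_-$, with a chosen order of the factors.

Let $\mathcal E$ be $\operatorname{End}_{\mathbb Z}H$ or $\operatorname{End}(E_+\times E_-)$. Let $*$ be the adjoint involution and $e_\pm$ the two projectors.

Since $w^*=w$, we have $e_+we_+=xe_+$ with $x\in\mathbb Z$. Put
$$m=D-x^2\neq0,\qquad f=e_-we_+.$$
From $w^2=D$ we get $f^*f=me_+$ and $e_-we_-=-xe_-$. At $p$, it follows that $E_+$ and $E_-$ are isogenous. They are supersingular: otherwise $K$ would contain the imaginary quadratic centre of $\mathcal E_{\mathbb Q}$.

At every place, $e_+$ and $w$ generate a copy of $M_2(\mathbb Q)$. Its centralizer is a quaternion algebra $B$, and $\mathcal E_{\mathbb Q}=B\otimes M_2(\mathbb Q)$. The centralizer of $F$ is $B\otimes F$. As in [Ya, §4], write $y\in\Lambda$ as $y=\delta+\beta w$ with $\delta,\beta\in B$ of trace zero. Put
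$$\alpha_\pm(y)=\delta\pm x\beta,\qquad b_\pm(y)=-\alpha_\pm(y)^2.$$
Then $e_\pm ye_\pm=\alpha_\pm(y)e_\pm$, so $b_+$ and $b_-$ are integral quadratic forms on $\Lambda$. Expanding gives
$$(w\pm x)y=\alpha_\pm(wy)+\alpha_\pm(y)w.\tag{4.1}$$

Let $y'=\delta-\beta w$, so that $2w\alpha_\pm(y)=(w\pm x)y+(w\mp x)y'$. The rational form $yy'+y'y$ is multiplied by $N_{F/\mathbb Q}(a)$ when $y$ is multiplied by $a\in F$. It is therefore a multiple of $q$. Squaring gives
$$4D\,b_\pm(y)=n\,q(y)-\operatorname{Tr}\bigl((w\pm x)^2y^2\bigr)\tag{4.2}$$
for a rational number $n$. It is an integer because $q$ is primitive. We call $(x,n)$ the *pair* of $z$.

Computing in the coordinates $y_1,y_2$ shows that both forms have discriminant
$$P=\frac{n^2-4m^2\tilde D}{16D}\in\mathbb Z\setminus\{0\}.\tag{4.3}$$
The commutator of the images under $\alpha_\pm$ of a basis of $\Lambda$ has square $P$. Hence:

> (4.4) For either sign, every homomorphism from the ring generated by $\alpha_\pm(\Lambda)$ to a commutative ring kills $P$.

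Fix $y$ with $q(y)$ prime to $D$, and an integer $c\equiv-\operatorname{Tr}(y^2)/q(y)\pmod D$. Since $\operatorname{Tr}(w\mathcal O_F)\subset D\mathbb Z$, (4.2) gives the first congruence below. The second follows from $\operatorname{Tr}(a)^2\equiv4N_{F/\mathbb Q}(a) \pmod D$ for $a\in\mathcal O_F$:
$$n\equiv cm,\qquad c^2\equiv4\tilde D\pmod D.\tag{4.5}$$

**Lemma 5.** There is an absolute constant $C_0\ge1$ such that all pairs satisfy
$$|x|\le C_0\sqrt D,\qquad|n|\le C_0D\sqrt{\tilde D}.\tag{4.6}$$
In particular $|P|\ll N^2$. Moreover, for a sign depending on $z$:

- (i) At infinity, $|n\pm2m\sqrt{\tilde D}|=4D\sqrt{\tilde D}\,\mu$. Also $\mu\gg N^{-2}$.
- (ii) At $p$, if $\theta_p>v_p(m)$, then $v_p\bigl(n/m\pm2\sqrt{\tilde D}\bigr)\ge\theta_p+v_p(D)-3v_p(m)$.

*Proof.* At $p$, both $m=\deg f$ and $-P$ are positive, which gives (4.6).

At infinity, use the Hermitian metric with matrix $Y^{-1}$. Then $|u_1|^2\ll1/Y_{11}$ and $|u_2|^2\ll Y_{11}$. The operator norm of $w$ is $\sqrt D$, so $|x|=|\langle u_1,wu_2\rangle|\ll\sqrt D$.

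The complex structure $I$ lies in $\Lambda\otimes\mathbb R$, and $q(I)=\pm\tilde D^{-1/2}$. The number $b_+(I)=\det(e_+Ie_+|H_+)$ is the real Gram determinant of $u_1,u_2$. It exceeds their Hermitian Gram determinant, which is $\mu$, by $\langle u_1,u_2\rangle^2=1$. So (4.2) gives
$$4D(1+\mu)=\pm n\tilde D^{-1/2}+4D-2m.$$
This proves the identity in (i) and the bound on $n$. Then $|P|\ge1$ gives $\mu\gg N^{-2}$.

For (ii), choose $y\in\Lambda$ with $p\nmid q(y)$. On the Lie algebra in characteristic zero, $y$ acts as $\delta_0+\beta_0w$ with scalars $\delta_0,\beta_0\in\mathbb C_p$. Its determinant there is $\pm\sqrt{\tilde D}q(y)$. The computation that gave (4.2) now gives
$$b_+(y)+(\delta_0+x\beta_0)^2=\frac{n\pm2m\sqrt{\tilde D}}{4D}\,q(y).\tag{4.7}$$
Modulo $t=t(z)$ the abelian scheme is a product. Take a basis of the integral Lie algebra adapted to this decomposition. Since $f^*f=me_+$ and $v_p(t)>v_p(m)$, the lower left entry of $w$ divides $m$. As $y$ is integral, so are $m\beta_0$ and $m\delta_0$.

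The upper left entry $u$ of $y$ satisfies $u^2\equiv-b_+(y)$ and $mu\equiv m(\delta_0+x\beta_0)$ modulo $t$. So $t$ divides $m^2$ times (4.7), which proves (ii). ∎

## 5. The multiplicity of a pair

Let $r_\pm$ be the largest integer whose square divides the form $b_\pm$. For a prime $\ell$, put $\rho_\pm=v_\ell(r_\pm)$ and $a=v_\ell(m)$. Define
$$\kappa_\ell=\min\Bigl(\rho_++\rho_-,\Bigl\lfloor\frac{\rho_++\rho_-+a}2\Bigr\rfloor\Bigr),\qquad W(x,n)=\prod_\ell\ell^{\kappa_\ell}.$$

**Proposition 6.** At infinity, the number of $z$ with pair $(x,n)$ is $\lessapprox W(x,n)$. At $p$, the sum of $\theta_p(z)$ over the $z$ with pair $(x,n)$ is $\lessapprox W(x,n)$. Such $z$ exist only if $p\mid P$.

*Proof.* Choosing $y$ with $v_\ell(b_\pm(y))$ minimal shows:

> (5.1) Some $\mathbb Z_\ell[\alpha_\pm(y)]$ is an order of conductor $\ll\ell^{\rho_\pm}$ in a quadratic étale algebra.

*Step 1: reduction to lattices.* The algebra $B$ is the Clifford algebra of $-b_+$, and (4.1) recovers the embedding of $K$. So two marked objects with the same pair have isomorphic algebras $\mathcal E_{\mathbb Q}$, compatibly with $K$ and $e_+$. These generate the algebra, so the isomorphism respects $*$.

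By Skolem–Noether it comes from a $K$-linear quasi-isogeny $\varphi_+\times\varphi_-$ that respects polarizations up to a rational scalar. In particular $\deg\varphi_+=\deg\varphi_-$. At infinity, read "linear isomorphism" and "determinant" for "quasi-isogeny" and "degree".

Fix one object. For $\ell\ne p$ (every $\ell$, at infinity), identify its two rational $\ell$-adic planes by $f$. Any other object gives two lattices in this plane, and so two vertices of the tree of $\mathrm{PGL}_2(\mathbb Q_\ell)$. They are at distance at most $a$. They lie respectively in the sets $S_\pm$ of vertices stable under $\alpha_\pm(\Lambda)$.

These vertices, for all $\ell$, determine the object once we also record the parity of $v_p(\deg\varphi_+)$, or at infinity the sign of $\deg\varphi_+$. Indeed, if two objects have the same data, we can rescale the map between them so that $\varphi_+$ is an isomorphism of degree $1$. Equality of degrees then makes $\varphi_-$ an isomorphism too.

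*Step 2: counting vertices.* Two stable vertices at distance $j$ give an action on $\mathbb Z/\ell^j$. By (4.4), $S_\pm$ has diameter at most $v_\ell(P)$. In particular $\#S_\pm\le1$ if $\ell\nmid P$.

By (5.1), $S_\pm$ lies within distance $\rho_\pm+v_\ell(2)$ of the set of vertices stable under a maximal quadratic order. That set is a vertex, an edge or a line. Projecting onto it gives
$$\#S_\pm\ll(1+v_\ell(P))\,\ell^{\rho_\pm}.$$
(Compare the appendix of [ELMV].)

Root the tree. A path from $S_+$ to $S_-$ takes $i$ steps towards the root and then $j$ steps away from it. For given $i,j$ there are at most $2\min(\ell^j\#S_+,\ell^i\#S_-)$ such paths. If $i+j\le a$, then
$$\min(\rho_++j,\rho_-+i)\le\lfloor(\rho_++\rho_-+a)/2\rfloor.\tag{5.2}$$
So there are $\ll(1+v_\ell(mP))^3\ell^{\kappa_\ell}$ admissible pairs of vertices. Multiplying over $\ell\mid P$, the number of marked objects is $\lessapprox\prod_{\ell\ne p}\ell^{\kappa_\ell}$. At infinity the object determines $z$, so that case is proved.

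*Step 3: lifts at $p$.* Fix a marked object. Distinct $z$ reducing to it give distinct homomorphisms from $\mathbb W[[t_+,t_-,t]]$ to $\mathfrak o$. Let $S$ be the image of the product of these maps. It is reduced, finite and flat over $\mathbb W$, and the $\mathcal O$-action lifts to it. Therefore
$$\sum_z\theta_p(z)\le v_p(N_{S/\mathbb W}\,t)=\operatorname{length}(S/tS).$$
Over $S/tS$ the projectors lift, hence so do $f$ and the endomorphisms $\alpha_\pm(y)$ of $E_\pm$. Apply (4.4) to the action on $\operatorname{Lie}E_+$. It shows that $P$ kills $S/tS$. So $p\mid P$, and the length is at most $v_p(P)\dim\bar S$, where $\bar S=S/(p,t)$.

We use a theorem of Keating [Ke] (see also [GK, §5]). In the characteristic $p$ deformation space of a supersingular elliptic curve, the locus to which an endomorphism generating an order of conductor $p^k$ lifts has length at most $2(1+p+\dots+p^k)$. By (5.1), $\bar S$ is thus a quotient of
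$$\overline{\mathbb F}_p[[t_+,t_-]]/(t_+^{d_+},t_-^{d_-}),\qquad d_\pm\ll p^{\rho_\pm}.$$
Hence $\dim\bar S\ll p^{\rho_++\rho_-}$.

Let $J_-(t_-)$ be the $j$-invariant of the deformation of $E_-$. Let $J_+(t_+)$ be that of the deformation of $E_+$ divided by the prime-to-$p$ part of $\ker f$. Both $J_\pm-J_\pm(0)$ vanish to order at most $12$. Over $\bar S$ these curves are linked by an isogeny of degree $p^a$. Kronecker's congruence [KM, Chapter 13] gives
$$\prod_{i+j=a}\bigl(J_+^{p^i}-J_-^{p^j}\bigr)=0\quad\text{in }\bar S.$$
The quotient of $\bar S$ by one factor has dimension at most $12\min(d_+p^j,d_-p^i)$. Summing over the factors and using (5.2), we conclude that $\dim\bar S\ll(1+a)p^{\kappa_p}$. Combine this with Step 2. ∎

## 6. Few conjugates are close to the product locus

Since $D$ is a fundamental discriminant, $x^2\equiv D\pmod g$ has $\ll2^{\omega(g)}$ solutions, where $\omega(g)$ counts the prime factors of $g$. Also $g\mid m$ forces $g\ll D$. Hence
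$$\#\{|x|\le C_0\sqrt D:\ g\mid m\}\lessapprox\sqrt{D/g}.\tag{6.1}$$

**Lemma 7.** Let $0<\varepsilon\le1$, and let $\mathcal X$ be a set of $\lessapprox\varepsilon N$ pairs occurring at our place. Then $\sum_{\mathcal X}W\lessapprox\varepsilon^{1/4}N$.

*Proof.* Squaring (4.1) shows that
$$r_\pm^2\mid(w\pm x)^2\mathfrak D.\tag{6.2}$$
Fix $\ell$ and put $d=v_\ell(\tilde D)$. We claim that
$$\kappa_\ell\le\min(d/2,\ d/4+a/2),\tag{6.3}$$
up to an additive constant when $\ell=2$.

Let $v$ extend $v_\ell$ to $F$, and let $v'$ be its conjugate. Then $v'(w\mp x)=v(w\pm x)$ and $v(\mathfrak D)+v'(\mathfrak D)=d$. Apply $v$ to (6.2) for one sign and $v'$ for the other. This gives
$$\rho_++\rho_-\le d/2+2\min_\pm v(w\pm x).$$
The minimum is bounded for $\ell=2$, and it is zero for odd $\ell\nmid\gcd(x,D)$. This proves (6.3) in those cases.

For odd $\ell\mid\gcd(x,D)$ we have $a=1$, and taking norms in (6.2) gives $4\rho_\pm\le d+2$. Then $\kappa_\ell\le\max\rho_\pm\le\lfloor(d+2)/4\rfloor$, which again gives (6.3).

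Put $r=\operatorname{lcm}(r_+,r_-)$ and $G=\gcd(m,\tilde D)$. From (6.3) and the definition of $\kappa_\ell$,
$$W\ll\min(r^2,\tilde D^{1/2}),\qquad W^2\ll G\min(r^2,\tilde D^{1/2}).$$
Fix $x$. By (6.2) there are $\lessapprox1$ choices for $(r_+,r_-)$. By (4.2), each choice confines $n$ to one class modulo $4Dr^2$, and so to $\ll1+\tilde D^{1/2}/r^2$ values. Therefore
$$\sum_nW\lessapprox\tilde D^{1/2},\qquad\sum_nW^2\lessapprox G\tilde D^{1/2}.$$
By (6.1), the $x$ with $G>\varepsilon^{-1/2}$ contribute $\lessapprox\varepsilon^{1/4}N$. By Cauchy–Schwarz, the rest of $\mathcal X$ contributes $\lessapprox(\varepsilon N\cdot\varepsilon^{-1/2}N)^{1/2}$. ∎

**Lemma 8.** Let $1\le M\le N^{O(1)}$. Among the integer pairs satisfying (4.5) and (4.6), each of the following conditions holds for $\lessapprox N(M^{-1/2}+N^{-1/4})$ pairs:

- (i) $|n\pm2m\sqrt{\tilde D}|\le D\sqrt{\tilde D}/M$, for a given sign;
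- (ii) $n\equiv c'm\pmod{DM}$, for given integers $M,c'$ with $c'^2\equiv4\tilde D\pmod{DM}$.

*Proof.* Each $x$ allows $\ll1+\sqrt{\tilde D}/M$ values of $n$. So the count is
$$\ll N(M^{-1}+\tilde D^{-1/2}).\tag{6.4}$$

For a second bound, put $D'=D$, $c'=c$ and $\alpha=(c\pm2\sqrt{\tilde D})/D$ in case (i). Put $D'=DM$ and $\alpha=c'/D'$ in case (ii). In both cases
$$\|\alpha(D-x^2)\|_{\mathbb R/\mathbb Z}\le1/J,\qquad J=M/(C_0\sqrt{\tilde D}).$$
Choose coprime integers $u,v$ with $1\le v\le2\sqrt{D'}$ and $|v\alpha-u|\le1/(2\sqrt{D'})$. The integer $n_0=vc'-uD'$ satisfies $|n_0|\le\frac12\sqrt{D'}+2v\sqrt{\tilde D}$. Since $n_0^2-4v^2\tilde D$ is a nonzero multiple of $D'$, we get $v\ge\frac14\sqrt{D'/\tilde D}$.

Put $X=C_0\sqrt D$. Weyl's method bounds the number of possible $x$ by
$$\lessapprox\frac XJ+X\Bigl(\frac1v+\frac1X+\frac v{JX^2}\Bigr)^{1/2}.$$
This is trivial for $J<1$. Otherwise, majorize by a Fejér kernel, apply Cauchy–Schwarz over the frequencies up to $J$, and difference once. Then use the divisor bound and the standard estimate
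$$\sum_{1\le j\le4JX}\min(X,\|j\alpha\|_{\mathbb R/\mathbb Z}^{-1})\ll(JX/v+1)(X+v\log2v).$$

Each of $1/v$, $1/X$ and $v/(JX^2)$ is $\ll\sqrt{\tilde D/D}$. So the count of pairs is $\lessapprox N\sqrt{\tilde D}\,(M^{-1}+N^{-1/2})$. The minimum of this bound and (6.4) gives the lemma. ∎

**Proposition 9.** We have $\mathbf E\log^+(1/\mu)\ll\mathcal L$, and $i_p\ll\mathcal L$ for every $p$.

*Proof.* Let $1\le M\le N$.

At infinity, a conjugate with $\mu\le1/(4M)$ has a pair satisfying Lemma 8(i). By Lemma 7, Proposition 6 and Lemma 4, such conjugates form a proportion $\lessapprox M^{-1/16}$ of $\mathcal G$. Since always $\mu\gg N^{-2}$,
$$\mathbf E\log^+(1/\mu)\le\log4M+e^{O(\mathcal L)}M^{-1/16}.$$

Now let $p$ be bad, so $p\ll N^2$. Let $k\ge1$ be least with $p^k>M$, and put $k'=\lceil k/2\rceil$. Conjugates with $\theta_p\le k-1$ contribute at most $\log M$ to $i_p$. Consider the pairs of the other conjugates.

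By (6.1), there are $\lessapprox NM^{-1/12}$ pairs with $v_p(m)>k/6$. For the rest, Lemma 5(ii) applies and gives
$$v_p\bigl(n/m\pm2\sqrt{\tilde D}\bigr)>v_p(D)+k'-1.$$
For a given sign, the numbers $n/m$ therefore lie in one class of $\mathbb Z_p$ modulo $Dp^{k'}$, and this class has square $4\tilde D$. Combine this with (4.5) at the other primes. We obtain condition (ii) of Lemma 8, with $p^{k'}\ge M^{1/2}$ in place of $M$.

Altogether there are $\lessapprox NM^{-1/12}$ pairs. Lemma 7, Proposition 6 and Lemma 4 give
$$i_p\le\log M+e^{O(\mathcal L)}M^{-1/48}.$$
In both estimates, take $\log M$ to be a large constant multiple of $\mathcal L$. ∎

## 7. The cusp

It remains to bound $\mathbf E\,Y_{22}$. A loss of $e^{O(\mathcal L)}$ would be too large here, so we need a sieve.

**Proposition 10.** $\mathbf E\,Y_{22}\ll(\log\log N)^{O(1)}$.

It suffices to average over one orbit $\mathcal T=\{(\gamma H,\xi)\}$. Write $H\bar H=\mathfrak c\mathcal O$, with $\mathfrak c$ a fractional ideal of $F$. The trace dual of $\mathcal O$ is $(w\Lambda\mathcal O)^{-1}$, so unimodularity gives $\xi\mathfrak c\Lambda=w^{-1}\mathcal O_F$.

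View $\beta\in F$ as the point $(\operatorname{Im}\phi_j(\xi\beta))_j$ of $\mathbb R^2$, with length $\|\beta\|$. For every ideal $\mathfrak e$, the lattice $\mathfrak{ce}$ is then dual to $\mathfrak e^{-1}\Lambda$ and has covolume $|\mathfrak e|/N$.

A period $u\in\gamma H$ has squared length $\asymp\|u\bar u\|$. The period $(0,1)$ has squared length $Y_{11}/\det Y\ll1/Y_{22}$. Let $\pi(\varepsilon)$ be the proportion of $\mathcal T$ having a period $u\ne0$ with $\|u\bar u\|\le\varepsilon$. The average of $Y_{22}$ over $\mathcal T$ is then
$$\ll1+\sum_{\varepsilon=2^{-j}\le1}\pi(\varepsilon)/\varepsilon.\tag{7.1}$$

### 7.1. The lattices are not too skew

Let $0\ne y\in\Lambda$. Then $|y_1y_2|\ge\sqrt{\tilde D}$. Also $|y_1^2-y_2^2|\ge\sqrt D$, because $y^2\in\mathcal O_F\setminus\mathbb Z$. So $y$ has length $\gg N^{1/4}$.

Let $\mathfrak k\mid\mathfrak D$. A nonzero vector of $\mathfrak k^{-1}\Lambda$ has length $\gg\tilde D^{1/4}|\mathfrak k|^{-1/2}$, by its norm. Its length is also $\gg N^{1/4}/|\mathfrak k|\ge N^{1/4}\tilde D^{-1/2}|\mathfrak k|^{-1/2}$. Take the geometric mean with weights $2/3$ and $1/3$. For every integral ideal $\mathfrak e$, this gives:

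> (7.2) Nonzero vectors of $(\mathfrak{ke})^{-1}\Lambda$ have length $\gg N^{1/12}|\mathfrak k|^{-1/2}|\mathfrak e|^{-1}$.

A plane lattice with covolume $V$ and minimum $\lambda$ has $\ll R^2/V+R/\lambda$ nonzero points of length at most $R$. Its dual has minimum $\lambda/V$. Hence $\pi(\varepsilon)=0$ for $\varepsilon<1/N$, and for $\mathfrak k\mid\mathfrak D$,
$$\#\{0\ne\beta\in\mathfrak{ck}:\|\beta\|\le\varepsilon\}\ll\varepsilon^2N/|\mathfrak k|+\varepsilon N^{11/12}|\mathfrak k|^{-1/2}.\tag{7.3}$$

### 7.2. A majorant for $\pi(\varepsilon)$

Let $\nu(\mathfrak b)$ count the invertible ideals $\mathfrak a\subset\mathcal O$ with $\mathfrak a\bar{\mathfrak a}=\mathfrak b\mathcal O$. At most $\nu(\beta\mathfrak c^{-1})$ members of $\mathcal T$ have a period $u$ with $u\bar u=\beta$. Indeed, $u$ is unique up to $T(\mathbb Q)$, and the ideal $u(\gamma H)^{-1}$ determines the member.

The function $\nu$ is multiplicative, and $\nu(\mathfrak p)=1+\chi(\mathfrak p)$ for $\mathfrak p\nmid\mathfrak D$. In general
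$$\nu(\mathfrak p^k)\le4(k+1)\,|\mathfrak p|^{\min(\lfloor k/2\rfloor,\,v_{\mathfrak p}(\mathfrak f))}.$$
For the first exponent, note that primitive ideals of index $\mathfrak p^j$ correspond to roots of a monic quadratic modulo $\mathfrak p^j$, and there are at most $2|\mathfrak p|^{\lfloor j/2\rfloor}$ roots. For the second, note that locally the map $\mathfrak a\mapsto\mathfrak a\mathcal O_K$ has fibres of size at most $[\mathcal O_{K,\mathfrak p}^\times:\mathcal O_{\mathfrak p}^\times]\le2|\mathfrak p|^{v_{\mathfrak p}(\mathfrak f)}$.

Let $\mathcal S$ be the set of odd primes $\mathfrak p\mid\mathfrak D$ with $|\mathfrak p|\le N^{1/12}$. Then $\#\mathcal S=\omega(\mathfrak D)-O(1)$. For $\mathfrak p\in\mathcal S$, choose a generator $u_{\mathfrak p}$ of $H_{\mathfrak p}$. For $\beta\in\mathfrak c$, let $\psi_{\mathfrak p}(\beta)$ be the quadratic residue symbol of $\beta/(u_{\mathfrak p}\bar u_{\mathfrak p})$ modulo $\mathfrak p$. If $\beta$ is the norm of a period, then $\psi_{\mathfrak p}(\beta)\in\{0,1\}$, because $4a\bar a\equiv(a+\bar a)^2\pmod{\mathfrak p}$ for $a\in\mathcal O_{\mathfrak p}$.

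Fix a smooth, compactly supported $\Phi\ge0$ on $\mathbb R^2$ with $\Phi\ge1$ on the unit disc. Put
$$\mathcal A(\beta)=\Phi(\beta/\varepsilon)\prod_{\mathfrak p\in\mathcal S}(1+\psi_{\mathfrak p}(\beta))\ge0.$$
Define a multiplicative function $\nu_0$ by $\nu_0(\mathfrak p)=1+\chi(\mathfrak p)$ for $\mathfrak p\nmid\mathfrak D$, and $\nu_0(\mathfrak p^k)=8(k+1)$ for all other prime powers. Sort the $\beta$ by the largest $\mathfrak g\mid\mathfrak f$ with $\beta\in\mathfrak{cg}^2$. This gives
$$\pi(\varepsilon)\le\frac{2^{-\#\mathcal S}}{\#\mathcal T}\sum_{\mathfrak g\mid\mathfrak f}|\mathfrak g|\,\nu_0(\mathfrak g^2)\,Z(\mathfrak g,\varepsilon),\tag{7.4}$$
where
$$Z(\mathfrak g,\varepsilon)=\sum_{0\ne\beta\in\mathfrak{cg}^2}\mathcal A(\beta)\,\nu_0(\beta\mathfrak c^{-1}\mathfrak g^{-2}).$$
The ideals occurring here have norm $\ll N\sqrt D\le N^2$.

### 7.3. Level of distribution

**Lemma 11.** For $0<\varepsilon\le1$ and every integral ideal $\mathfrak e$,
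$$\sum_{0\ne\beta\in\mathfrak{ce}}\mathcal A(\beta)=\widehat\Phi(0)\,\varepsilon^2N/|\mathfrak e|+O(N^{0.99}).$$

*Proof.* We may include $\beta=0$. Let $\mathfrak k\mid\mathfrak D$, and let $\Psi$ be a function on $\mathfrak{ce}/\mathfrak{cek}$ whose Fourier coefficients, normalized as averages, are at most $\Theta|\mathfrak k|^{-1/2}$ in absolute value. Apply Poisson summation, and bound the nonzero frequencies in $(\mathfrak{ke})^{-1}\Lambda$ using (7.2). This gives
$$\sum_{\beta\in\mathfrak{ce}}\Psi(\beta)\Phi(\beta/\varepsilon)=\widehat\Psi(0)\widehat\Phi(0)\frac{\varepsilon^2N}{|\mathfrak e|}+O\bigl(\Theta(|\mathfrak k|^{1/2}+N^{11/12})\bigr).\tag{7.5}$$
The same holds uniformly when $\Phi$ is multiplied by one of its translates.

Expand $\mathcal A$ into the $\lessapprox1$ characters $\psi_{\mathfrak k}=\prod_{\mathfrak p\mid\mathfrak k}\psi_{\mathfrak p}$, and let $\Sigma_{\mathfrak k}$ be the corresponding sum. The term $\mathfrak k=1$ gives the main term. Let $\mathfrak k\ne1$. We may assume it is prime to $\mathfrak e$, since otherwise $\Sigma_{\mathfrak k}=0$. If $|\mathfrak k|\le N^{11/6}$, then (7.5) and the evaluation of Gauss sums give $\Sigma_{\mathfrak k}\ll N^{11/12}$.

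For larger $\mathfrak k$ we use Heath-Brown's $q$-analogue of van der Corput's method [HB]. Write $\mathfrak k=\mathfrak k_1\mathfrak k_2$ with $N^{1/6}\le|\mathfrak k_1|\le N^{1/4}$. Then $N\le|\mathfrak k_2|\le N^{11/6}$. Cauchy–Schwarz over the classes modulo $\mathfrak{cek}_1$ gives
$$|\Sigma_{\mathfrak k}|^2\le|\mathfrak k_1|\sum_{\beta'\in\mathfrak{cek}_1}\Bigl|\sum_{\beta\in\mathfrak{ce}}\psi_{\mathfrak k_2}(\beta)\psi_{\mathfrak k_2}(\beta+\beta')\,\Phi\bigl(\tfrac\beta\varepsilon\bigr)\Phi\bigl(\tfrac{\beta+\beta'}\varepsilon\bigr)\Bigr|.$$
Only $\|\beta'\|\ll1$ contributes. For $\beta'=0$ the inner sum is $\ll N$.

For $\beta'\ne0$, put $\mathfrak j=\gcd(\beta'\mathfrak c^{-1},\mathfrak k_2)$. Weil's bound for mixed character sums [IK, Chapter 11] allows $\Theta=2^{\omega(\mathfrak k_2)}|\mathfrak j|^{1/2}$, including at frequency zero. So the inner sum is $\lessapprox|\mathfrak j|^{1/2}N^{11/12}$. Count the $\beta'$ by applying (7.3) to $\mathfrak k_1\mathfrak j$. We get
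$$|\Sigma_{\mathfrak k}|^2\lessapprox|\mathfrak k_1|N+N^{23/12}+N^{11/6}|\mathfrak k_1|^{1/2}\ll N^{47/24}.$$
Since $47/48<0.99$, the lemma follows. ∎

### 7.4. The sieve

Put $Q=N^{1/1000}$.

**Lemma 12.** If $Q^{-1}\le\varepsilon\le1$ and $|\mathfrak g|\le Q$, then
$$Z(\mathfrak g,\varepsilon)\ll\varepsilon^2N|\mathfrak g|^{-2}L(1,\chi)(\log\log N)^{O(1)}.$$

*Proof.* We follow the method of Erdős and Shiu [Sh2]. Put $X=\widehat\Phi(0)\varepsilon^2N/|\mathfrak g|^2\gg NQ^{-4}$. Attach to each $\beta$ the ideal $\mathfrak b=\beta\mathfrak c^{-1}\mathfrak g^{-2}$ and the weight $\mathcal A(\beta)$. By Lemma 11, the $\mathfrak b$ divisible by $\mathfrak e$ have total weight $X/|\mathfrak e|+O(N^{0.99})$. By Lemma 3, it suffices to prove
$$Z\ll X\exp\sum_{|\mathfrak p|\le Q}\frac{\nu_0(\mathfrak p)-1}{|\mathfrak p|}.\tag{7.6}$$
The right side is $\gg X/\log^2Q$.

Let $C_1$ be a large constant, chosen below. Discard the $\mathfrak b$ that are divisible by either of the following:

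- a prime power $\mathfrak p^k$ with $|\mathfrak p|\le Q^{1/2}<|\mathfrak p|^k$;
- an ideal of norm in $(Q^{1/2},Q]$ all of whose primes have norm at most $e^{4C_1}$.

The first kind has weight $\ll XQ^{-1/4}$, because $\sum_{\mathfrak p}\min(Q^{-1/2},|\mathfrak p|^{-2})\ll Q^{-1/4}$. So does the second, because there are only $(\log Q)^{O(1)}$ such ideals. Since $\nu_0\lessapprox1$, both are negligible.

Order the prime powers of each remaining $\mathfrak b$ by the norms of their primes. Write $\mathfrak b=\mathfrak b_1\mathfrak b_2$, where $\mathfrak b_1$ is the longest initial product of norm at most $Q$. Put $s=1$ if $\mathfrak b_2$ has no prime of norm at most $Q^{1/2}$. Otherwise define $s\ge2$ by $Q^{1/(s+1)}<|\mathfrak p|\le Q^{1/s}$, where $\mathfrak p$ is the first prime of $\mathfrak b_2$. In that case $|\mathfrak b_1|>Q^{1/2}$, the primes of $\mathfrak b_1$ have norm at most $Q^{1/s}$, and $Q^{1/s}>e^{4C_1}$.

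In all cases $\mathfrak b_2$ has $O(s)$ prime factors counted with multiplicity. So $\nu_0(\mathfrak b_2)\le C_2^s$, with $C_2$ independent of $C_1$. Given $s$ and $\mathfrak b_1$, apply the upper bound sieve of level $Q$ [IK, Chapter 6]. Its dimension is at most $2$, uniformly in $F$. The total weight of the possible $\mathfrak b_2$ is
$$\ll\frac X{|\mathfrak b_1|}\prod_{|\mathfrak p|\le Q^{1/(s+1)}}\Bigl(1-\frac1{|\mathfrak p|}\Bigr)+Q^2N^{0.99}\ll\frac{s^2X}{|\mathfrak b_1|}\prod_{|\mathfrak p|\le Q}\Bigl(1-\frac1{|\mathfrak p|}\Bigr).$$

For $s\ge2$, use Rankin's trick with $\sigma=C_1s/\log Q\le1/4$. Since $\sum_{|\mathfrak p|\le Q^{1/s}}(|\mathfrak p|^\sigma-1)/|\mathfrak p|\ll_{C_1}1$, it gives
$$\sum_{\mathfrak b_1}\frac{\nu_0(\mathfrak b_1)}{|\mathfrak b_1|}\ll_{C_1}e^{-C_1s/2}\exp\sum_{|\mathfrak p|\le Q}\frac{\nu_0(\mathfrak p)}{|\mathfrak p|}.$$
For $s=1$ the same bound follows directly from the Euler product. Choose $C_1$ with $e^{C_1/2}\ge2C_2$ and sum over $s$. This proves (7.6). ∎

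*Proof of Proposition 10.* Insert (7.4) into (7.1). By (7.3) and Lemma 4, each term $(\mathfrak g,\varepsilon)$ contributes $\lessapprox\varepsilon/|\mathfrak g|+N^{-1/12}$. There are $\lessapprox1$ terms with $\varepsilon\ge 1/N$. So those with $\varepsilon<Q^{-1}$ or $|\mathfrak g|>Q$ contribute $O(1)$ in total.

For the other terms, use Lemmas 12 and 4. The factors $L(1,\chi)$ and $2^{\omega(\mathfrak D)}$ cancel, leaving
$$\ll(\log\log N)^{O(1)}\sum_{\varepsilon=2^{-j}\le1}\varepsilon\sum_{\mathfrak g\mid\mathfrak f}\frac{\nu_0(\mathfrak g^2)}{|\mathfrak g|}\ll(\log\log N)^{O(1)}.\qquad∎$$

## 8. Proof of the theorems

Theorem 2(a) was proved in §3. Part (b) follows from (2.3) and Propositions 9 and 10. Part (c) is contained in Proposition 9.

If $C$ has $s$ bad primes and $\Delta$ is large, Theorem 2 gives
$$\log\Delta\ll\sum_pi_p\ll s\,\frac{\log\Delta}{\log\log\Delta}.$$
Hence $s\gg\log\log\Delta$. There are finitely many orders of bounded discriminant, and finitely many principally polarized abelian surfaces with CM by each. Torelli's theorem completes the proof of Theorem 1. ∎
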